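# The Ising–Sherrington–Kirkpatrick model at all temperatures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Comets, Guerra and Toninelli computed the pressure of a lattice Ising model with additional Sherrington–Kirkpatrick (SK) couplings when both interactions are weak. We compute it for all parameters, by a Parisi formula with a unique minimizer. For ferromagnets we find the exact zero-field critical line. We show that in dimensions one and two any SK perturbation destroys spontaneous magnetization. We also extend their central limit theorem to every SK temperature.

## 1. Results

Let $K:\mathbb Z^d\to\mathbb R$ be even and summable, with $K(0)=0$. Fix $\kappa,\beta>0$ and $h\in\mathbb R$. Put $J_{ij}=\kappa K(i-j)$ and $\ell=\sum_j|J_{0j}|$. For finite $\Lambda\subset\mathbb Z^d$, $n=|\Lambda|$ and $\sigma\in\{\pm1\}^\Lambda$, set
$$\nu_\Lambda(\sigma)=e^{\frac12\sum_{i,j} J_{ij}\sigma_i\sigma_j+h\sum_i\sigma_i},\qquad \mathcal H(\sigma)=\frac{\beta}{\sqrt{2n}}\sum_{i,j}g_{ij}\sigma_i\sigma_j,$$
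$$Z_\Lambda=\sum_\sigma\nu_\Lambda(\sigma)e^{\mathcal H(\sigma)},\qquad \phi_\Lambda(x)=\log\sum_\sigma\nu_\Lambda(\sigma)e^{x\cdot\sigma},$$
where the $g_{ij}$ are independent standard Gaussians. Limits in $\Lambda$ are along growing cubes. The pressure is $p=\lim\frac1n\mathbb E\log Z_\Lambda$, and the pure Ising pressure is $p^I=\lim\frac1n\phi_\Lambda(0)$. We write $R=\sigma\cdot\tau/n$ for the overlap and $W$ for standard Brownian motion.

### Previous results

Comets, Giacomin and Lebowitz [1] proved $p=p^I+\beta^2/4$ for ferromagnets at $h=0$ and high temperature. Comets, Guerra and Toninelli [2] treated exponentially decaying $K$. For $\kappa\le\kappa_0(h)$ and $\beta\le\beta_0(h)$, both small, they proved
$$p=\inf_{0\le q\le1}\Big\{\lim_\Lambda\tfrac1n\mathbb E\phi_\Lambda(\beta W_q)+\tfrac{\beta^2}4(1-q)^2\Big\}\tag{RS}$$
and a central limit theorem for $\log Z_\Lambda$. To my knowledge these are still the best rigorous results for this model.

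Much more is known when $K=0$: the Parisi formula [3,4], uniqueness of its minimizer [5], the central limit theorem at all temperatures [6], and the exact replica symmetric region [7]. Parisi formulas also exist for additional mean-field interactions [8,9] and for independent vector spins of fixed dimension [10]. Convexity of the Parisi functional in fixed dimension is studied in [11].

### New results

Let $\alpha$ be the distribution function of a probability measure on $[0,1]$. Let $\Phi=\Phi_{\Lambda,\alpha}$ solve
$$\partial_q\Phi+\tfrac{\beta^2}2\big(\Delta\Phi+\alpha(q)|\nabla\Phi|^2\big)=0\ \text{ on }[0,1]\times\mathbb R^\Lambda,\qquad\Phi(1,\cdot)=\phi_\Lambda,\tag{1}$$
and define
$$\mathcal P_\Lambda(\alpha)=\frac1n\Phi(0,0)-\frac{\beta^2}2\int_0^1q\,\alpha(q)\,dq .$$

**Theorem 1.** *For all $d,K,\kappa,\beta,h$, the functionals $\mathcal P_\Lambda$ converge uniformly to a strictly convex functional $\mathcal P$, and*
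$$p=\min_\alpha\mathcal P(\alpha).$$
*If $\mu$ is the measure of the unique minimizer, then $\mathbb E\langle R^2\rangle\to\int q^2\,d\mu$.*

The expression in braces in (RS) equals $\mathcal P(1_{[q,1]})$. So (RS) holds exactly when $\mu$ is a point mass.

Call $K$ *ferromagnetic* if $K\ge0$ and its support generates $\mathbb Z^d$. In that case let $\chi(z)=\langle\sigma_0\sigma_z\rangle$ be the two-point function of the free infinite-volume state of the pure zero-field Ising model. Put
$$B(\kappa)=\sum_z\chi(z)^2\in[1,\infty],\qquad m^*(\kappa)=\partial_hp^I(\kappa,0+).$$
We also use the low-dimensionality condition
$$d\le2\quad\text{and}\quad\sum_z|z||K(z)|<\infty.\tag{L}$$

**Theorem 2.**

(a) *For any $K$, (RS) holds for all $h$ if $\beta^2+\ell\le1$.*

*Now let $K$ be ferromagnetic.*

(b) *If $\beta^2B(\kappa)\le1$, then (RS) holds for all $h$.*

(c) *At $h=0$, $p=p^I+\beta^2/4$ if and only if $\beta^2B(\kappa)\le1$.*

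(d) *Assume $m^*(\kappa)=0$ or (L). If $\beta^2B(\kappa)>1$, then (RS) fails for all $h$ near $0$.*

For the nearest-neighbour chain, $\chi(z)=(\tanh\kappa)^{|z|}$, so the critical line is $\beta^2\cosh2\kappa=1$. In the ordered phase of the planar Ising model $B=\infty$, so at $h=0$ every $\beta>0$ breaks replica symmetry.

**Theorem 3.** *Under (L), $h\mapsto p$ is differentiable on $\mathbb R$ for all $\kappa,\beta>0$. In particular there is no spontaneous magnetization.*

**Theorem 4.** *Assume one of the following:*

(i) *$\ell\le1/200$, with $\beta$, $h$ and the signs of $K$ arbitrary;*

(ii) *$K$ is ferromagnetic and (L) holds, with $\kappa,\beta,h$ arbitrary;*

(iii) *$K$ is ferromagnetic, $m^*(\kappa)=0$, and (RS) holds.*

*Then $\frac1n\operatorname{Var}\log Z_\Lambda\to v$ and $n^{-1/2}(\log Z_\Lambda-\mathbb E\log Z_\Lambda)\Rightarrow N(0,v)$. If $h=0$ then $v=0$. If $h\ne0$ then $v>0$, and $v$ is given by (20).*

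Thus the central limit theorem of [2] holds with $\beta_0=\infty$ and with $\kappa_0$ independent of $h$. We do not determine the replica symmetric region at a fixed $h\neq0$.

The identity $p=\inf\mathcal P$ comes from a block reduction to [10]. Strict convexity and Theorems 2–4 need estimates on (1) that are uniform in $n$, and these are the main work.

## 2. Tools

Constants $c,C>0$ never depend on $\Lambda$. We often drop the subscript $\Lambda$.

### 2.1 Quoted results

Besides standard Gaussian tools and the FKG and Griffiths inequalities, we use the following.

**(A) Vector spins** [10, Theorem 1.1]. Let $P_1$ be a probability measure on the unit ball of $\mathbb R^D$. Let $H_N$ be a centered Gaussian field on $\mathbb R^{D\times N}$ with covariance $N\xi(ss'^{\mathsf T}/N)$. Assume that $\xi$ is smooth, convex and invariant under transposition, that $\xi(0)=0$, and that $\xi$ and $\nabla\xi$ are increasing on the positive semidefinite cone. Then
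$$\lim_N\frac1N\mathbb E\log\int e^{H_N(s)-\frac N2\xi(ss^{\mathsf T}/N)}dP_1^{\otimes N}=\inf_\pi\Big\{\mathbb E\log\iint e^{w(\gamma)\cdot s-\frac12s\cdot\nabla\xi(\pi(1))s}\,dP_1\,d\mathfrak R+\frac12\int_0^1\theta(\pi)\Big\}.$$
Here $\theta(A)=A\cdot\nabla\xi(A)-\xi(A)$, and $\pi$ ranges over left-continuous increasing paths of positive semidefinite matrices on $[0,1]$. The measure $\mathfrak R$ is the Ruelle cascade with uniform overlap $\gamma\wedge\gamma'$. The Gaussian field $w$ has covariance $\nabla\xi(\pi(\gamma\wedge\gamma'))$.

For step paths, such cascade averages are computed by iterating the Cole–Hopf maps $F\mapsto m^{-1}\log\mathbb Ee^{mF}$ over the Gaussian increments [12, Theorem 2.9].

**(B) Dobrushin–Föllmer estimate** [13, Proposition 8.34]. Let $\ell<1$, $|J|=(|J_{ij}|)$ and $\mathsf D=\sum_{k\ge0}|J|^k$. Any Ising measure with couplings dominated by $|J|$ and arbitrary fields satisfies
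$$|\operatorname{Cov}(A,A')|\le\tfrac14\sum_{j,l}\operatorname{osc}_j(A)\,\mathsf D_{jl}\operatorname{osc}_l(A').$$

**(C) Ding–Song–Sun inequality** [14, Theorem 1.1 and Corollary 1.3]. In a finite ferromagnet, for any field $x$ and any field $y\ge0$,
$$\langle\sigma_i\rangle_{x+y}-\langle\sigma_i\rangle_{x-y}\le2\langle\sigma_i\rangle_y,\qquad\operatorname{Cov}_x(\sigma_i,\sigma_j)\le\langle\sigma_i\sigma_j\rangle_0 .$$

**(D) Raoufi's theorem** [15, Theorem 1]. For ferromagnetic $K$, every translation-invariant zero-field Ising Gibbs state is a mixture of the plus and minus states. All of them therefore have two-point function $\chi$.

### 2.2 The Parisi equation

This calculus follows [5,16]. We need the slightly more general equation
$$\mathcal N\Psi:=\partial_q\Psi+\tfrac{\beta^2}2\big(\operatorname{tr}(T\nabla^2\Psi)+a\,\nabla\Psi\cdot T\nabla\Psi\big)=0.\tag{2}$$
Here $a(q)\in[0,1]$, the matrix $T(q)\succeq0$ is piecewise constant, and $\Psi(1,\cdot)$ is the log-Laplace transform of a positive measure on a hypercube.

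For a step function $a$, the solution is given by the Cole–Hopf maps. Let $dX=\beta^2aT\nabla\Psi\,dq+\beta T^{1/2}dW$, and put $M_q=\nabla\Psi(q,X_q)$ and $H_q=\nabla^2\Psi(q,X_q)$. Differentiating (2) and applying Itô's formula gives
$$dM=\beta HT^{1/2}dW,\qquad H_q=\mathbb E\Big[H_1+\beta^2\int_q^1aHTH\,ds\,\Big|\,\mathcal F_q\Big].\tag{3}$$
The matrix $H_1$ is a covariance matrix with diagonal $1-M_{1,i}^2$. Since $a\le1$, it follows that
$$|\partial_i\Psi|\le1,\qquad\nabla^2\Psi\succeq0,\qquad\partial_i^2\Psi\le1.\tag{4}$$
In particular $|\partial_q\Phi|\le\beta^2n$.

For another function $\tilde\Psi$ with bounded derivatives, let $Y_0=0$ and $dY=\frac{\beta^2}2aT(\nabla\Psi+\nabla\tilde\Psi)dq+\beta T^{1/2}dW$. Itô's formula gives
$$(\Psi-\tilde\Psi)(0,0)=\mathbb E\Big[(\Psi-\tilde\Psi)(s,Y_s)+\int_0^s\mathcal N\tilde\Psi(q,Y_q)\,dq\Big].\tag{5}$$
The same holds from any starting point, so $\Psi$ is uniformly Lipschitz in $a\in L^1$. At fixed $n$, Gronwall's lemma applied to the differentiated equation bounds all higher spatial derivatives uniformly in $a$. Solutions, together with (3)–(5), therefore extend to general $a$ by approximation.

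Applying (5) to $\Phi_{\alpha'}$ and $\Phi_\alpha$ gives
$$\mathcal P_\Lambda(\alpha')-\mathcal P_\Lambda(\alpha)=\frac{\beta^2}2\int_0^1(\alpha'-\alpha)\Big(\frac1n\mathbb E|\nabla\Phi_\alpha(q,Y_q)|^2-q\Big)dq,\tag{6}$$
where $\|Y_q-\beta W_q\|_\infty\le\beta^2\int_0^q\alpha'$.

Let $\mathcal L=\partial_q+\frac{\beta^2}2\Delta+\beta^2\alpha\nabla\Phi\cdot\nabla$ be the generator of $X$ for (1). If $\Phi'$ solves (1) with another terminal condition, then $U=\Phi-\Phi'$ satisfies
$$\mathcal LU=\tfrac{\beta^2}2\alpha|\nabla U|^2.\tag{7}$$

Itô's formula and completion of the square give the Auffinger–Chen representation
$$\Phi(0,0)=\max_u\mathbb E\Big[\phi\Big(\beta W_1+\beta^2\int_0^1\alpha u\,dq\Big)-\frac{\beta^2}2\int_0^1\alpha|u|^2dq\Big].\tag{8}$$
The maximum is over bounded progressively measurable $u$, and is attained at $u=M$.

We use two further facts.

* **Deleting couplings.** Deleting a set of bonds changes $\Phi$ by at most the sum of their $|J_{ij}|$, uniformly in $(q,x)$. This follows from (5). Also, $\Phi$ is additive over non-interacting components.
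* **Monotonicity.** If $K\ge0$, all entries of $\nabla^2\Phi$ are nonnegative. For $\phi$ this is FKG. A Cole–Hopf step turns $\nabla^2F$ into $\tilde{\mathbb E}\nabla^2F+m\widetilde{\operatorname{Cov}}(\nabla F)$, computed under a log-supermodular density, so FKG applies again.

### 2.3 A lower bound on the Hessian

**Lemma 5.** *Uniformly in $\Lambda,\alpha,q,x$, we have $\nabla^2\Phi(q,x)\succeq c\operatorname{diag}(e^{-4|x_i|})$.*

*Proof.* First let $q=1$, and write $\langle\cdot\rangle$ for the Gibbs measure defining $\phi(x)$. Put $t_i=\tanh(h+x_i+\sum_jJ_{ij}\sigma_j)$ and $S_i=\sigma_i-t_i$. Then $S_i$ is orthogonal to every function not involving $\sigma_i$. Hence $\langle S_i\sigma_j\rangle=\delta_{ij}v_i$, where
$$v_i=\langle S_i^2\rangle=\langle1-t_i^2\rangle\in[e^{-2(|h|+\ell+|x_i|)},1].$$
For $j\ne i$, write $t_j=A+A'\sigma_i$ with $A,A'$ not involving $\sigma_i$ and $|A'|\le|J_{ij}|$. This gives $|\langle S_iS_j\rangle|=|\langle A'(1-t_i^2)\rangle|\le|J_{ij}|$.

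For $y\in\mathbb R^\Lambda$, the centered variable $S=\sum v_iy_iS_i$ therefore satisfies
$$\langle S^2\rangle\le(1+\ell)\sum v_i^2y_i^2,\qquad\langle S\,(y\cdot\sigma)\rangle=\sum v_i^2y_i^2 .$$
By Cauchy–Schwarz, $\operatorname{Var}(y\cdot\sigma)\ge(1+\ell)^{-1}\sum v_i^2y_i^2$. This is the claim for $q=1$.

For $q<1$, use $H_q\succeq\mathbb E[H_1|\mathcal F_q]$ and $|X_{1,i}-X_{q,i}|\le\beta^2+\beta|W_{1,i}-W_{q,i}|$. ∎

## 3. Proof of Theorem 1

**Convergence.** Fix a cube $Q$ and put $D=|Q|$ and $\epsilon_Q=D^{-1}\sum_{i\in Q,j\notin Q}|J_{ij}|$. By summability, $\epsilon_Q\to0$ as $Q$ grows. Cover all but $o(n)$ sites of $\Lambda$ by $N$ disjoint translates of $Q$, and delete every bond that is not inside one translate. The resulting solution $\Phi^\sharp$ satisfies
$$\|\Phi_\Lambda-\Phi^\sharp\|_\infty\le(\epsilon_Q+o(1))n.\tag{9}$$
By additivity, $\limsup_\Lambda\sup_\alpha|\mathcal P_\Lambda-\mathcal P_Q|\le\epsilon_Q$. So $\mathcal P_\Lambda$ converges uniformly. By (6) the limit is continuous on the $L^1$-compact set of distribution functions, and hence has a minimizer.

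**The formula.** Make the same deletion in $Z_\Lambda$ and remove the uncovered sites. Removing them changes the covariance of $\mathcal H$ by $o(n)$ uniformly. By Gaussian interpolation, the pressure changes in total by at most $\epsilon_Q+o(1)$.

The new model has the form (A). The measure $P_1$ is the law of $\sigma/\sqrt D$ under the normalized $\nu_Q$, and $\xi(A)=\frac{D\beta^2}2(\operatorname{tr}A)^2$. The self-overlap correction is the constant $ND\beta^2/4$. With $r=\beta^2\operatorname{tr}\pi$, we have $\nabla\xi(\pi)=Dr\,I$ and $\theta=\xi$. So the limiting pressure per site of the block model is
$$\inf_r\Big\{\frac{\beta^2}4+\mathcal E_Q(r)+\frac1{4\beta^2}\int_0^1r^2\Big\},\tag{10}$$
where $r$ ranges over bounded nonnegative increasing paths and
$$\mathcal E_Q(r)=\frac1D\mathbb E\log\int e^{\phi_Q(w(\gamma))}d\mathfrak R-\frac{r(1)}2 .$$
Here $w$ has covariance $r(\gamma\wedge\gamma')I$. Note that $\mathcal E_Q$ does not depend on $\beta$.

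Let $\alpha$ be the distribution function of $r/\beta^2$. Solve (1) on $Q$ with terminal time $\bar q\ge\max(1,r(1)/\beta^2)$ in place of $1$. By the cascade recursion, the expression in braces in (10) equals
$$\frac{\beta^2}4+\frac1D\Phi(0,0)-\frac{\beta^2\bar q}2+\frac{\beta^2}2\int_0^{\bar q}q(1-\alpha)\,dq.$$
As in (6), replacing $\alpha$ by $1$ on $[1,\bar q]$ changes this by
$$\frac{\beta^2}2\int_1^{\bar q}(1-\alpha)\big(D^{-1}\mathbb E|\nabla\Phi|^2-q\big)dq\le0 .$$
After the replacement it equals $\mathcal P_Q(\alpha)$. So (10) is $\inf\mathcal P_Q$. Letting $Q$ grow gives $p=\min\mathcal P$.

**Strict convexity.** Let $X,M,H$ be associated with $\alpha$, with $X_0=0$, and put $\Gamma(q)=\frac1n\mathbb E|M_q|^2$. Given $\alpha'$, set
$$\Xi=\beta^2\int_0^1(\alpha'-\alpha)M_q\,dq,\qquad A(s)=\int_s^1(\alpha'-\alpha)\,dq.$$
Use the control $u=M$ in (8) for $\alpha'$, and expand $\phi(X_1+\Xi)$ to second order. Since $|\Xi_i|\le\beta^2$ and $\mathbb EM_1\cdot M_q=n\Gamma(q)$, Lemma 5 gives
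$$\Phi_{\alpha'}(0,0)-\Phi_\alpha(0,0)\ge\frac{n\beta^2}2\int_0^1(\alpha'-\alpha)\Gamma\,dq+c\sum_i\mathbb Ee^{-4|X_{1,i}|}\Xi_i^2.$$
We have $\Xi=\beta^2(A(0)M_0+\int A\,dM)$. By (3) and Lemma 5,
$$\mathbb E\Xi_i^2\ge\beta^6\int_0^1 A(s)^2\,\mathbb EH_{s,ii}^2\,ds\ge c\|A\|_2^2 .$$
Also $\mathbb Ee^{4|X_{1,i}|}\Xi_i^2\le C$, so Cauchy–Schwarz gives $\mathbb Ee^{-4|X_{1,i}|}\Xi_i^2\ge c\|A\|_2^4$. Hence
$$\mathcal P_\Lambda(\alpha')\ge\mathcal P_\Lambda(\alpha)+\frac{\beta^2}2\int_0^1(\alpha'-\alpha)(\Gamma(q)-q)\,dq+c\|A\|_2^4.\tag{11}$$
Apply (11) from the midpoint of a segment to its two endpoints, and add. The linear terms cancel and $c$ does not depend on $\Lambda$. So $\mathcal P$ is strictly convex.

**The overlap.** Use (10) at another inverse temperature $\beta'$, with $r$ equal to $\beta^2$ times the quantile function of $\mu$. Letting $Q$ grow,
$$p(\beta')\le p(\beta)+\frac{\beta'^2-\beta^2}4+\frac{\beta^4}4\big(\beta'^{-2}-\beta^{-2}\big)\int q^2d\mu .$$
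A convex function touched from above by a differentiable function is differentiable at the contact point. Hence $\partial_\beta p=\frac\beta2(1-\int q^2d\mu)$. By convexity, the finite-volume derivatives $\frac\beta2(1-\mathbb E\langle R^2\rangle)$ converge to this value. ∎

## 4. Proof of Theorem 2(a)–(c)

Put $\rho_\Lambda(s)=\frac1n\mathbb E|\nabla\phi(\beta W_s)|^2\in[0,1]$.

**Sufficiency.** Suppose that
$$\beta^2\sum_j(\partial_i\partial_j\phi(x))^2\le1\quad\text{for all }\Lambda,i,x.\tag{12}$$
By the intermediate value theorem, choose $q\in[0,1]$ with $\rho_\Lambda(q)=q$. If $h=0$, choose $q=0$. Let $\alpha=1_{[q,1]}$.

For $s\ge q$, $\Phi(s,\cdot)$ is $\phi$ plus a constant. For $s<q$ it is a Gaussian average of $\phi$ plus a constant. Hence $\Gamma(q)=q$, and by (3), (12) and Jensen's inequality,
$$\Gamma'(s)=\frac{\beta^2}n\mathbb E\operatorname{tr}H_s^2\le1 .$$
So $(\alpha'(s)-\alpha(s))(\Gamma(s)-s)\ge0$ for all $\alpha'$ and $s$. By (11), $\alpha$ minimizes $\mathcal P_\Lambda$. Uniform convergence now gives (RS), and gives $p=p^I+\beta^2/4$ when $h=0$.

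In case (a), (B) gives $|\partial_i\partial_j\phi|\le\min(1,\mathsf D_{ij})$. The row sums of $\mathsf D$ are $(1-\ell)^{-1}$, so (12) holds.

For ferromagnets, FKG, (C) and Griffiths' inequality give $0\le\partial_i\partial_j\phi\le\chi(i-j)$. So (12) holds when $\beta^2B\le1$. This proves (b) and one direction of (c).

**Necessity in (c).** Let $h=0$ and suppose $p=p^I+\beta^2/4=\mathcal P(1_{[0,1]})$. Gaussian integration by parts gives
$$\mathcal P_\Lambda(1_{[q,1]})-\mathcal P_\Lambda(1_{[0,1]})=\frac{\beta^2}2\int_0^q(s-\rho_\Lambda(s))\,ds,$$
and the limit is nonnegative for each $q$. So there are growing cubes $\Lambda_k$ and $s_k\in(0,1/k]$ with $\rho_{\Lambda_k}(s_k)\le(1+1/k)s_k$.

Fix $z\neq0$ and add $b\sum_i\sigma_i\sigma_{i+z}$ to the pure Ising exponent. Tangents to the pressure correspond to translation-invariant Gibbs states [13, Chapter 16]. By (D), the limiting pressure is differentiable at $b=0$, with derivative $\chi(z)$. Adding the field $\beta W_{s_k}$ changes the pressure by at most $\beta\sqrt{s_k}$. By convexity, the model on $\Lambda_k$ with this field satisfies
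$$\frac1n\sum_i\mathbb E\langle\sigma_i\sigma_{i+z}\rangle\to\chi(z).$$
Since $\rho_{\Lambda_k}(s_k)\to0$, it follows that $\frac1n\sum_i\mathbb E\,\partial_i\partial_{i+z}\phi(\beta W_{s_k})\to\chi(z)$. This also holds for $z=0$.

Bessel's inequality for the Gaussian coordinates, followed by Cauchy–Schwarz, gives for any $L$
$$\rho_\Lambda(s)\ge\frac{\beta^2s}n\sum_{i,j}\big(\mathbb E\,\partial_i\partial_j\phi(\beta W_s)\big)^2\ge\beta^2s\sum_{|z|\le L}\Big(\frac1n\sum_i\mathbb E\,\partial_i\partial_{i+z}\phi(\beta W_s)\Big)^2 .$$
Take $(\Lambda,s)=(\Lambda_k,s_k)$ and divide by $s_k$. Letting $k\to\infty$ and then $L\to\infty$ gives $\beta^2B\le1$. ∎

## 5. The bottom of the support, and Theorem 3

From now on $\alpha$ is the minimizer of $\mathcal P$, and
$$q_0=\min\operatorname{supp}\mu,\qquad f_\Lambda=\Phi_\Lambda(q_0,\cdot),\qquad\eta=\beta W_{q_0}.$$
Since $\alpha=0$ on $[0,q_0)$,
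$$\psi_\Lambda(b):=\tfrac1n\Phi(0,b\mathbf 1)=\tfrac1n\mathbb Ef(\eta+b\mathbf 1).$$
By Theorem 1 at field $h+b$, these convex functions converge to a limit $\psi$.

Suppose $q_0<1$, and use (6) with $\alpha'=\alpha1_{[q_0+\epsilon,1]}$. The left side has a nonnegative limit, and $\int_{q_0}^{q_0+\epsilon}\alpha>0$. Therefore
$$\limsup_\Lambda\ \inf_{q_0\le q\le q_0+\epsilon}\tfrac1n\mathbb E|\nabla\Phi(q,Y_q)|^2\le q_0+\epsilon.\tag{13}$$
Here $Y_{q_0}=\eta$. By (4), for $q_0\le q\le q_0+\epsilon$,
$$\mathbb E\sup_y|\Phi(q,Y_q+y)-f(\eta+y)|\le Cn\sqrt\epsilon.\tag{14}$$

**Lemma 6.** *If $h>0$, then $\psi'(0-)>0$ and $q_0\ge\psi'(0-)^2$. By symmetry, $q_0>0$ whenever $h\ne0$.*

*Proof.* The function $\psi_\Lambda$ is symmetric about $-h$, and $\psi_\Lambda''(b)\ge ce^{-4|b|}$ by Lemma 5. So $0<\psi'(0-)\le1$, and we may assume $q_0<1$. By convexity and (14),
$$\tfrac1n\mathbb E\,\mathbf 1\cdot\nabla\Phi(q,Y_q)\ge\delta^{-1}\big(\psi_\Lambda(0)-\psi_\Lambda(-\delta)-C\sqrt\epsilon\big).$$
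Combine this with (13) and Cauchy–Schwarz. Then let $\epsilon\to0$, followed by $\delta\to0$. ∎

The next lemma is a form of the Aizenman–Wehr rounding theorem [17]; see also [18]. Since $f$ need not be the log-partition function of an Ising model, we give a proof that uses only convexity, Lipschitz bounds and approximate additivity.

**Lemma 7.** *If (L) holds and $q_0>0$, then $\psi$ is differentiable at $0$.*

*Proof.* Let $m_\pm=\psi'(0\pm)$, and let $Q$ be a cube with $n$ sites. By (L), $\sum_{i\in Q,j\notin Q}|J_{ij}|\le C_0\sqrt n$. Put $C_1=2C_0+2$ and
$$\Theta_Q^\pm=\inf_{b>0}\frac{f_Q(\eta\pm b\mathbf 1)-f_Q(\eta)+C_1\sqrt n}{nb}\in[-1,1].$$

We first show that $\Theta_Q^+\to m_+$ in probability. Tile a large cube $V$ by translates $Q'$ of $Q$, and let $x=\eta+n^{-1/2}\mathbf 1$. By convexity, deletion of the bonds leaving $Q'$, and (4),
$$b\sum_{i\in Q'}\partial_if_V(x)\le f_V(x+b\mathbf 1_{Q'})-f_V(x)\le f_{Q'}(\eta+b\mathbf 1)-f_{Q'}(\eta)+C_1\sqrt n .$$
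So $\frac1n\sum_{i\in Q'}\partial_if_V(x)\le\Theta_{Q'}^+$. Averaging gives $\mathbb E\Theta_Q^+\ge\psi_V'(n^{-1/2})$. Letting $V$ grow, $\mathbb E\Theta_Q^+\ge m_+$.

On the other hand, for each fixed $b>0$, Gaussian concentration gives $\Theta_Q^+\le(\psi(b)-\psi(0))/b+o(1)$ in probability. Hence $(\Theta_Q^+-m_+)_+\to0$ in $L^1$, and so $\Theta_Q^+\to m_+$. In the same way $\Theta_Q^-\to-m_-$.

Suppose $m_+>m_-$. Take $b=A/\sqrt n$, with $A$ a large constant. Then with probability tending to one, $x=\eta$ satisfies
$$f_Q(x+b\mathbf 1)+f_Q(x-b\mathbf 1)-2f_Q(x)\ge\sqrt n.$$
For fixed $k$, the vector $kb\mathbf 1$ has Euclidean norm $kA$. Since $q_0>0$, the Cameron–Martin formula shows that the same inequality holds at $x=\eta+kb\mathbf 1$, again with probability tending to one.

Sum these inequalities over $k=1,\dots,k_0$, with $k_0>2A$. The left side telescopes, and by (4) it is at most $2nb=2A\sqrt n$. The right side is $k_0\sqrt n$, a contradiction. ∎

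**Proof of Theorem 3.** By Theorem 1, $p(h+b)-p(h)\le\psi(b)-\psi(0)$, and $p$ is convex in $h$. By Lemma 7, $p$ is differentiable at every $h$ with $q_0(h)>0$, and there $p'(h)=\psi'(0)$. By Lemma 6 this covers all $h\ne0$.

Let $m=p'(0+)\ge0$. For $h>0$, Lemma 6 gives $q_0(h)\ge p'(h)^2\ge m^2$. The functional $\mathcal P$ is 1-Lipschitz in $h$, so compactness and uniqueness make $\mu$ weakly continuous in $h$. Hence $q_0(0)\ge m^2$.

If $m>0$, then $q_0(0)>0$, so $p$ is differentiable at $0$. Since $p$ is even, this forces $m=0$, a contradiction. Thus $m=0$, and $p$ is differentiable at $0$. ∎

## 6. Stability under small changes of the field

Define
$$\Omega_\delta=\sup_{\|y\|_\infty\le\delta}\|\nabla f(\eta+y)-\nabla f(\eta)\|_1,\qquad\omega(\delta)=\limsup_\Lambda\tfrac1n\mathbb E\Omega_\delta .$$
We say that **(U)** holds if $\omega(\delta)\to0$ as $\delta\to0$.

**Proposition 8.** *If $q_0>0$, each hypothesis of Theorem 4 implies (U).*

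*Proof in cases (ii) and (iii).* By monotonicity,
$$\tfrac1n\mathbb E\Omega_\delta\le\psi_\Lambda'(\delta)-\psi_\Lambda'(-\delta).$$
In case (ii), apply Lemma 7. In case (iii), $f$ is $\phi$ plus a constant, so (C) gives $\omega(\delta)\le2\partial_hp^I(\kappa,\delta+)$. This tends to $2m^*(\kappa)=0$.

*Proof in case (i).* Let $\Phi^i$ and $\Phi^{ik}$ solve (1) with all bonds at $i$, respectively at $i$ and at $k$, deleted. For $i\ne k$ put
$$U_i=\Phi-\Phi^i,\qquad U_{ik}=\Phi-\Phi^{ik},\qquad V_{ik}=U_i+U_k-U_{ik}.$$
Then $|U_i|\le\ell$ and $|U_{ik}|\le2\ell$. The function $U_i-V_{ik}=\Phi^k-\Phi^{ik}$ does not depend on $x_k$. We will bound $V_{ik}$ by a summable function of $i-k$ that does not depend on $\Lambda$ or $\beta$.

*Step 1: terminal values.* Multiply the bonds at $i$ by $s$ and the bonds at $k$ by $t$. Then $V_{ik}(1,\cdot)=\int_0^1\!\int_0^1\partial_s\partial_t\phi\,ds\,dt$. The integrand is $J_{ik}\langle\sigma_i\sigma_k\rangle+\operatorname{Cov}(A_i,A_k)$, where $A_i$ and $A_k$ are the $s$- and $t$-derivatives of the exponent. They satisfy $\operatorname{osc}_jA_i\le2(|J|+\ell I)_{ij}$, and likewise for $A_k$. By (B),
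$$|V_{ik}(1,\cdot)|\le\mathsf d(i-k):=\big(|J|+(|J|+\ell I)\mathsf D(|J|+\ell I)\big)_{ik},$$
and $\|\mathsf d\|_1\le\ell+4\ell^2/(1-\ell)\le2\ell$.

*Step 2: an energy inequality.* For $s\in[0,1]$, define the BMO-type norm
$$[F]_s^2=\sup_{q\ge s,\,x}\beta^2\,\mathbb E\Big[\int_q^1|F(r,X_r)|^2dr\,\Big|\,X_q=x\Big].$$
If $U$ satisfies (7) and $|U|\le b$, then $\mathcal L(U+b)^2\ge\beta^2|\nabla U|^2$. Hence $[\nabla U_i]_s\le2\ell$ and $[\nabla U_{ik}]_s\le4\ell$.

Put $c_s(0)=2\ell$. For $z\ne0$, put $c_s(z)=\max_{i-k=z}[\nabla V_{ik}]_s$, an empty maximum being $0$. The function $c_s$ is even. Since $\partial_lU_i=\partial_lV_{il}$ for $l\ne i$, we have $[\partial_lU_i]_s\le c_s(i-l)$ for all $l$. By (7),
$$\mathcal LV_{ik}=\tfrac{\beta^2}2\alpha\big(\nabla V_{ik}\cdot\nabla(U_i+U_k+U_{ik})-2\nabla U_i\cdot\nabla U_k\big).$$
By Cauchy–Schwarz, from any starting point $(q,x)$ with $q\ge s$,
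$$\|V_{ik}(1,\cdot)\|_\infty+\mathbb E\int_q^1|\mathcal LV_{ik}|\,dr\le N_{ik}:=(\mathsf d+c_s*c_s)(i-k)+4\ell[\nabla V_{ik}]_s .$$
Itô's formula gives $|V_{ik}|\le N_{ik}$ at all times in $[s,1]$. Applied to $V_{ik}^2$, it gives $[\nabla V_{ik}]_s^2\le3N_{ik}^2$. Since $8\ell\le1/2$, we obtain
$$[\nabla V_{ik}]_s\le2N_{ik}\le4(\mathsf d+c_s*c_s)(i-k).\tag{15}$$

*Step 3: closing the estimate.* Put $\mathsf e=4\mathsf d+2\ell1_{\{0\}}$, so that $\|\mathsf e\|_1\le10\ell\le1/20$. By (15),
$$c_s\le\mathsf e+4c_s*c_s .$$
This excludes $\|c_s\|_1=1/10$. At fixed $\Lambda$, the norm $\|c_s\|_1$ is continuous in $s$ and equals $2\ell$ at $s=1$. Hence $\|c_0\|_1<1/10$.

The map $c\mapsto\mathsf e+4c*c$ is an order-preserving contraction of the nonnegative $\ell^1$ ball of radius $1/10$. Its fixed point $\bar c$ does not depend on $\Lambda$, and iteration gives $c_0\le\bar c$. By (15), $2|V_{ik}|\le\bar c(i-k)$.

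*Step 4: conclusion.* For $k\ne i$, the oscillation of $U_i$ in $x_k$ is now at most $\bar c(i-k)$. Also $|\partial_kU_i|\le2$ for all $k$. So for $\|y\|_\infty\le\delta$,
$$|U_i(q,x+y)-U_i(q,x)|\le\vartheta(\delta):=2\delta+\sum_z\min(\bar c(z),2\delta),$$
and $\vartheta(\delta)\to0$ as $\delta\to0$.

The difference on the left has second $x_i$-derivative at most $2$ in absolute value. By Taylor's formula, its first $x_i$-derivative is at most $2\sqrt{\vartheta(\delta)}$ in absolute value. Finally, $\partial_i\Phi^i$ depends only on $x_i$ and is 1-Lipschitz. Hence $\omega(\delta)\le\delta+2\sqrt{\vartheta(\delta)}$. ∎

We use (U) through the following inequality, valid for every differentiable convex $F$:
$$\|\nabla F(0)-\nabla f(\eta)\|_1\le\frac2\delta\sup_y|F(y)-f(\eta+y)|+\Omega_\delta.\tag{16}$$
To prove it, let $e$ be the sign vector of $\nabla F(0)-\nabla f(\eta)$. Then combine the convexity bounds $\delta e\cdot\nabla F(0)\le F(\delta e)-F(0)$ and $f(\eta+\delta e)-f(\eta)\le\delta e\cdot\nabla f(\eta+\delta e)$.

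Below, $\zeta(\epsilon)$ denotes a quantity of the form $C\inf_\delta(\sqrt\epsilon/\delta+\omega(\delta))$. Under (U) it tends to $0$ with $\epsilon$.

## 7. Self-consistency, and Theorem 2(d)

For $|s|\le q_0$, let $\eta^1,\eta^2$ be jointly Gaussian copies of $\eta$ with cross-covariance $\beta^2sI$. Put
$$G_\Lambda(s)=\tfrac1n\mathbb E\,\nabla f(\eta^1)\cdot\nabla f(\eta^2).$$

**Proposition 9.** *Assume $q_0>0$ and (U). Then $G_\Lambda$ converges uniformly to a 1-Lipschitz function $G:[-q_0,q_0]\to[-q_0,q_0]$, analytic in the interior. Moreover $G(q_0)=q_0$, and $G(s)>s$ for $0\le s<q_0$.*

*Proof.* Apply (16) to $F=\Phi^\sharp(q_0,\eta+\cdot)$ and use (9). This gives
$$\limsup_\Lambda\|G_\Lambda-G_Q\|_\infty\le4\epsilon_Q/\delta+2\omega(\delta),$$
so $G_\Lambda$ converges uniformly.

The Hermite expansion gives $G_\Lambda(s)=\sum_ka_{k,\Lambda}(s/q_0)^k$, with $a_{k,\Lambda}\ge0$ and $\sum_ka_{k,\Lambda}\le1$. By Vitali's theorem the coefficients converge. So $G$ is also a power series with nonnegative coefficients.

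*Upper bound at $q_0$.* If $q_0<1$, then (13), (14) and (16) give $G(q_0)\le q_0+\epsilon+\zeta(\epsilon)$. Hence $G(q_0)\le q_0$. If $q_0=1$ this is trivial.

*Lower bound.* Fix $s\in[0,q_0)$, and use (6) with $\alpha'=\max(\alpha,\epsilon1_{[s,1]})$. Since $\alpha>0$ on $(q_0,1]$, the interval $[q_0,1]$ contributes $o(\epsilon)$, uniformly in $\Lambda$. For $q<q_0$,
$$\nabla\Phi(q,Y_q)=\mathbb E[\nabla f(\eta+Y_q-\beta W_q)\,|\,\mathcal F_q],\qquad\|Y_q-\beta W_q\|_\infty\le\beta^2\epsilon.$$
Also $G_\Lambda(q)=\frac1n\mathbb E|\mathbb E[\nabla f(\eta)|\mathcal F_q]|^2$. So $\frac1n\mathbb E|\nabla\Phi(q,Y_q)|^2$ is within $\frac2n\mathbb E\Omega_{\beta^2\epsilon}$ of $G_\Lambda(q)$. Let $\Lambda$ grow, divide by $\epsilon$, and let $\epsilon\to0$. Minimality of $\alpha$ gives
$$\int_s^{q_0}(G(q)-q)\,dq\ge0\qquad(0\le s<q_0).$$
It follows that $G(q_0)=q_0$, and then that $G'(q_0-)\le1$. Since the coefficients are nonnegative, $|G|\le q_0$ and $|G'|\le1$.

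*Strictness.* The function $G(s)-s$ is nonincreasing and vanishes at $q_0$. If it vanished earlier, analyticity would give $G(s)\equiv s$. Let $L_i$ be the projection of $\partial_if(\eta)$ onto the linear functions of $\eta$. We would then have
$$\tfrac1n\sum_i\mathbb EL_i^2\to q_0,\qquad\tfrac1n\sum_i\mathbb E(\partial_if(\eta)-L_i)^2\to0 .$$
Since $\mathbb EL_i^2\le1$, a positive fraction of the Gaussian variables $L_i$ would have variance at least $q_0/2$. For each of them, $|\partial_if|\le1$ gives $\mathbb E(\partial_if-L_i)^2\ge\mathbb E(|L_i|-1)_+^2\ge c$. This is a contradiction. ∎

**Corollary 10.** *Under any hypothesis of Theorem 4, $q_0=0$ if and only if $h=0$.*

*Proof.* Lemma 6 covers $h\ne0$. If $h=0$, then $f$ is even, so $G_\Lambda(0)=0$. By Propositions 8 and 9 this rules out $q_0>0$. ∎

**Proof of Theorem 2(d).** Suppose (RS) holds at $h=0$. Then hypothesis (ii) or (iii) of Theorem 4 holds, so $\mu=\delta_0$ by Corollary 10. This contradicts (c). Both sides of (RS) are continuous in $h$, so (RS) also fails near $0$. ∎

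## 8. Disorder chaos, and Theorem 4

We follow the route from disorder chaos to Gaussian fluctuations of Chen, Dey and Panchenko [6]. The coupled bound is the Guerra–Talagrand bound [3,4], with parameters as in [19]. What is new is that both estimates on this bound are uniform in $n$.

For $t\in(0,1)$, let $g^t=tg+\sqrt{1-t^2}\,g'$, where $g'$ is an independent copy of $g$. Let $\mathcal H^t$ be the corresponding Hamiltonian. Under $\langle\cdot\rangle_t$, sample $\sigma$ and $\tau$ independently from the systems with disorder $g$ and $g^t$.

If $q_0=0$, put $u_t=0$. If $q_0>0$ and (U) holds, let $u_t$ be the unique fixed point of the contraction $u\mapsto G(tu)$ of $[-q_0,q_0]$.

**Proposition 11.** *If $q_0=0$ or (U) holds, then $\mathbb E\langle|R-u_t|\rangle_t\to0$ for every $t\in(0,1)$.*

*Proof.* For an attainable overlap $u$, put
$$Z(u)=\sum_{\sigma\cdot\tau=nu}\nu(\sigma)\nu(\tau)e^{\mathcal H(\sigma)+\mathcal H^t(\tau)}.$$
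Fix $\varrho>0$. We will show that
$$\tfrac1n\mathbb E\log Z(u)\le2p-c+o(1)\quad\text{uniformly over }|u-u_t|\ge\varrho.\tag{17}$$
The proposition then follows from Gaussian concentration and a union bound over the $n+1$ values of $u$.

*Step 1: the coupled bound.* Let $\iota\in\{\pm1\}$ be the sign of $u$, and put $t_q=t1_{\{q<|u|\}}$. Let $\Psi_\lambda$ solve (2) on $\mathbb R^{2n}$ with
$$T=\begin{pmatrix}1&\iota t_q\\ \iota t_q&1\end{pmatrix}\otimes I,\qquad a=\frac\alpha{1+t_q},$$
$$\Psi_\lambda(1,x)=\log\sum_{\sigma,\tau}\nu(\sigma)\nu(\tau)e^{x^1\cdot\sigma+x^2\cdot\tau+\lambda\sigma\cdot\tau}.$$
We claim that
$$\tfrac1n\mathbb E\log Z(u)\le\tfrac1n\Psi_\lambda(0,0)-\lambda u-\beta^2\int_0^1q\alpha\,dq.\tag{18}$$

The field $\mathcal H(\sigma)+\mathcal H^t(\tau)$ has covariance $n\xi(\mathbf R)$, where $\mathbf R$ is the $2\times2$ overlap matrix of two pairs and
$$\xi(A)=\tfrac{\beta^2}2(A_{11}^2+A_{22}^2+tA_{12}^2+tA_{21}^2).$$
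Let $\Pi(q)$ have diagonal entries $q$ and off-diagonal entries $\iota\min(q,|u|)$. Then $\nabla\xi(\Pi(q))\otimes I=\beta^2\int_0^qT$, and $\Pi(1)$ is the self-overlap matrix of every pair in $Z(u)$.

First replace $a$ by a step distribution function with an atom at $1$. Take a cascade $(v_\gamma)$ whose overlap $q_{\gamma\gamma'}$ has distribution function $a$, with $q_{\gamma\gamma}=1$. Take independent Gaussian fields $w_\gamma\in\mathbb R^{2n}$ and $y_\gamma\in\mathbb R$, with covariances $\nabla\xi(\Pi(q_{\gamma\gamma'}))\otimes I$ and $n\xi(\Pi(q_{\gamma\gamma'}))$.

The covariance of $\mathcal H(\sigma)+\mathcal H^t(\tau)+y_\gamma$ exceeds that of $w_\gamma\cdot(\sigma,\tau)$ by $n\xi(\mathbf R-\Pi(q_{\gamma\gamma'}))$. This is nonnegative and vanishes on the diagonal. Gaussian interpolation therefore gives
$$\mathbb E\log Z(u)+\mathbb E\log\sum_\gamma v_\gamma e^{y_\gamma}\le\mathbb E\log\sum_\gamma v_\gamma\sum_{\sigma\cdot\tau=nu}\nu(\sigma)\nu(\tau)e^{w_\gamma\cdot(\sigma,\tau)}.$$
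On the right, insert $e^{\lambda(\sigma\cdot\tau-nu)}$ and drop the constraint. By the cascade recursion, the result is $\Psi_\lambda(0,0)-\lambda nu$, while the second term on the left is $\frac n2\int a\,d\xi(\Pi)$. Pass to the original $a$ by $L^1$ continuity. For it, $\frac12\int a\,d\xi(\Pi)=\beta^2\int q\alpha\,dq$. This proves (18).

We compare $\Psi_\lambda$ with $\tilde\Psi=\Phi(q,x^1)+\Phi(q,x^2)$. A direct computation gives
$$\mathcal N\tilde\Psi=-\frac{\beta^2t_q\alpha}{2(1+t_q)}\big|\nabla\Phi(q,x^1)-\iota\nabla\Phi(q,x^2)\big|^2\le0.\tag{19}$$
Each coordinate of the diffusion $Y$ in (5) has drift at most $\beta^2\alpha$ in absolute value. Fix a small $\epsilon\in(0,\varrho)$.

*Step 2: the case $|u|\ge q_0+\epsilon$.* Take $\lambda=0$ and $q\in[q_0+\epsilon/2,q_0+\epsilon]$. Put $m^k=\nabla\Phi(q,Y^k_q)$.

If $Y$ had no drift, $Y_q$ would have density at most $\prod_{k,i}Ce^{-c(x_i^k)^2}$, because $t<1$. By Lemma 5, the map $x\mapsto(\nabla\Phi(q,x^1),\nabla\Phi(q,x^2))$ is injective, with Jacobian at least $\prod_{k,i}ce^{-4|x_i^k|}$. So $(m^1,m^2)$ would have density at most $C^n$ on $[-1,1]^{2n}$. The event $|m^1-\iota m^2|^2\le\delta^2n$ would then have probability at most $(C\delta)^n$.

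The Girsanov density that restores the drift has second moment at most $e^{Cn}$. By Cauchy–Schwarz, the true probability is at most $(C\delta)^{n/2}$. Taking $\delta$ small gives $\mathbb E|m^1-\iota m^2|^2\ge cn$.

Since $\alpha(q_0+\epsilon/2)>0$, (5) and (19) give $\Psi_0(0,0)\le2\Phi(0,0)-cn$. With (18), this proves (17) in this case. If $q_0=0$, the proof is complete.

*Step 3: the case $|u|<q_0+\epsilon$, with $q_0>0$.* Put $q_1=\min(q_0+\epsilon,1)$ and $\alpha_1=\alpha(q_1)>0$, and take $\lambda=\pm\alpha_1\epsilon$. On $[q_1,1]$ we have $T=I$ and $a=\alpha\in[\alpha_1,1]$.

Start the diffusion $X$ of $\Phi$ from $(q_1,x)$. Let $\pi_x$ be the average of the Ising measure with additional field $X_1$. By (7),
$$\mathcal Le^{-bU}=\tfrac{\beta^2}2\,b(b-\alpha)|\nabla U|^2e^{-bU}.$$
We use this twice. First take $b=1$ and $U=\tilde\Psi-\Psi_\lambda$, along the diffusion of $\tilde\Psi$, which consists of two independent copies of $X$. This gives a submartingale, so
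$$(\Psi_\lambda-\tilde\Psi)(q_1,x^1,x^2)\le\log(\pi_{x^1}\otimes\pi_{x^2})(e^{\lambda\sigma\cdot\tau}).$$
Next take $b=\alpha_1$ and $U=\Phi-\Phi(\cdot,\cdot+y)$. This gives a supermartingale. With Jensen's inequality $\langle e^{\alpha_1y\cdot\sigma}\rangle\le\langle e^{y\cdot\sigma}\rangle^{\alpha_1}$ and convexity, we get
$$\log\pi_x(e^{\alpha_1y\cdot\sigma})\le\alpha_1\big(\Phi(q_1,x+y)-\Phi(q_1,x)\big)\le\alpha_1\,y\cdot\nabla\Phi(q_1,x+y).$$

Let $\bar u=\iota\min(|u|,q_0)$. The process $Y$ has no drift before $q_0$, so $Y_{q_0}=(\eta^1,\eta^2)$ is Gaussian with cross-covariance $\beta^2t\bar uI$. Now put $m^k=\nabla f(\eta^k)$ and
$$E_k=\sup_{\|y\|_\infty\le\epsilon}\|\nabla\Phi(q_1,Y^k_{q_1}+y)-m^k\|_1.$$
By (16) and the argument for (14), $\frac1n\mathbb EE_k\le\zeta(\epsilon)+o(1)$, uniformly in $u$.

For every vector $e$ with $\|e\|_\infty\le1$, the supermartingale bound gives
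$$\log\pi_{Y^k_{q_1}}(e^{\lambda e\cdot\sigma})\le\lambda\, e\cdot m^k+|\lambda|E_k .$$
Integrate first over $\sigma$ with $e=\tau$, and then over $\tau$ with $e=m^1$. This yields
$$(\Psi_\lambda-\tilde\Psi)(q_1,Y_{q_1})\le\lambda\,m^1\cdot m^2+|\lambda|(E_1+E_2).$$
Use (5) with $s=q_1$, together with (18) and (19), and choose the better sign of $\lambda$. We obtain
$$\tfrac1n\mathbb E\log Z(u)\le2p-\alpha_1\epsilon\big(|G(t\bar u)-u|-2\zeta(\epsilon)\big)+o(1).$$
Since $G$ is 1-Lipschitz, $|G(t\bar u)-u|\ge(1-t)|u-u_t|-2\epsilon$. Choosing $\epsilon$ with $2\epsilon+2\zeta(\epsilon)<(1-t)\varrho$ proves (17). ∎

**Proof of Theorem 4.** By Proposition 8, Proposition 11 applies. Let $F=n^{-1/2}(\log Z_\Lambda-\mathbb E\log Z_\Lambda)$. The Gaussian covariance identity
$$\operatorname{Cov}(F_1,F_2)=\int_0^1\mathbb E\,\nabla F_1(g)\cdot\nabla F_2(g^t)\,dt$$
gives, for smooth $\varphi$ with bounded derivative,
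$$\mathbb EF\varphi(F)=\frac{\beta^2}2\int_0^1\mathbb E\big[\varphi'(F)\langle R^2\rangle_t\big]dt=v\,\mathbb E\varphi'(F)+o(1)\|\varphi'\|_\infty,\qquad v:=\frac{\beta^2}2\int_0^1u_t^2\,dt.$$
Taking $\varphi(x)=x$ gives $\mathbb EF^2\to v$. Taking $\varphi(x)=e^{isx}$ gives
$$\frac d{ds}\mathbb Ee^{isF}=-sv\,\mathbb Ee^{isF}+o(1)|s|,$$
so $\mathbb Ee^{isF}\to e^{-vs^2/2}$.

If $h=0$, then $q_0=0$ by Corollary 10, and $v=0$.

If $h\ne0$, then $q_0>0$. By Proposition 9, the map $s\mapsto t=s/G(s)$ is an increasing bijection from $[0,q_0]$ to $[0,1]$, and $u_t=G(s)$. Hence
$$\int_0^1u_t^2\,dt=\int_0^{q_0}(G-sG')\,ds=2\int_0^{q_0}G\,ds-q_0^2 .$$
Therefore
$$v=\beta^2\int_0^{q_0}\big(G(s)-s\big)\,ds>0.\tag{20}$$
∎

By the same covariance identity, (20) can be written $v=\lim\frac1n\operatorname{Var}f(\eta)-\beta^2q_0^2/2$. When $\mu$ is a point mass, $f$ is $\phi$ plus a constant. So $v$ is the random-field Ising variance minus $\beta^2q_0^2/2$, as found in [2].
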